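\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Roman{theo}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}\newtheorem{defi}{Definition}
\theoremstyle{remark}\newtheorem{rem}{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\Lie}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sep}{\begin{center}- - -\end{center}}

\title{Local Uniformization of Pfaff Equations for Arbitrary Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Our purpose is to prove the next result.

\begin{theo}\label{th:I}
Let $K/k$ be a finitely generated extension of fields of characteristic zero and let $\mathcal F\subset\Omega_{K/k}$ be any one-dimensional $K$-vector subspace. For every valuation $\nu$ of $K/k$ and every projective model $X_0$ of $K/k$, there is a non-singular projective model $X$ dominating $X_0$ such that $\mathcal F$ is log-final at the center of $\nu$ in $X$.
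\end{theo}

We call $\mathcal F$ a \emph{Pfaff equation}. Fern\'andez-Duque \cite{FD} reached this conclusion under three hypotheses: the forms of $\mathcal F$ satisfy $\omega\wedge d\omega=0$, the valuation is $k$-rational, and it is archimedean. He conjectured that the last two can be removed. Theorem \ref{th:I} removes all three. Besides containing that conjecture, it shows that local uniformization does not depend on integrability. It applies, for instance, to singular contact structures.

\sep

Let us define the final points. Let $R$ be the local ring of a regular point of a model, with a regular system of parameters $(x,y)=(x_1,\dots,x_r,y_1,\dots,y_m)$. If the point is not closed, we also choose $u=(u_1,\dots,u_q)$ in $R$ lifting a transcendence basis of the residue field. Denote by $\Omega_R(\log x)$ the free $R$-module of the forms
$$\omega=\sum_{i=1}^r a_i\frac{dx_i}{x_i}+\sum_{l=1}^q a_{r+l}\,du_l+\sum_{j=1}^m b_j\,dy_j,\qquad a_i,b_j\in R .$$
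The equation $\mathcal F$ is \emph{log-final} in these coordinates if some $\omega\in\mathcal F\cap\Omega_R(\log x)$, and hence a generator of this module, satisfies
$$(a_1,\dots,a_{r+q})\not\subset(x_1,\dots,x_r)+\m_R^2 .$$
The point is \emph{log-elementary} if some $a_i$ of the generator is a unit, and \emph{log-canonical} otherwise. At a $k$-rational point these are the definitions of \cite{FD}.

We say that $(x,u)$ are \emph{independent variables} of a valued field if the $\nu(x_i)$ form a $\mathbb Q$-basis of the divisible hull of the value group, and the $u_l$ are units whose residues form a transcendence basis of the residue field. Extending the terminology of \cite{CRS,FD}, we call $\mathcal A=(R;x,u,y)$ a \emph{parameterized regular local model} if $R$ is the local ring of the center of $\nu$ and $(x,u)$ are independent variables. Theorem \ref{th:I} follows from a more precise statement.

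\begin{theo}\label{th:II}
Let $K/k$, $\mathcal F$ and $\nu$ be as in Theorem \ref{th:I}, and let $\Phi$ be a finite set of non-zero elements of the valuation ring. There is a parameterized regular local model $(R;x,u,y)$ in which $\mathcal F$ is log-final and every element of $\Phi$ is a unit times a monomial in $x$.
\end{theo}

\sep

Local uniformization of varieties in characteristic zero is due to Zariski \cite{Za}, and their global resolution to Hironaka \cite{Hi}. For codimension one foliations, reduction of singularities was proved by Seidenberg \cite{Se} in dimension two and by Cano \cite{Ca} in dimension three. Belotto da Silva and Spicer \cite{BS} extend it to pull-backs of such foliations. Vector fields in dimension three are uniformized along all valuations in \cite{CRS}.

In arbitrary dimension, the closest works are \cite{FD} and its development by Cano and Fern\'andez-Duque \cite{CFD}. Both concern integrable forms and rational valuations of rank one. For varieties, the general case reduces to rank one \cite{NS}, but \cite{CFD} points out that foliations present new difficulties.

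These two works construct their models by explicit blow-ups with non-singular centers. We do not claim such a factorization of $X\to X_0$. Our result is also local along $\nu$: we do not prove a global reduction of singularities for Pfaff equations.

\sep

Along a valuation of rank one, the size of a $1$-form is measured by Temkin's K\"ahler seminorm \cite{Te1}. A form may be \emph{dominant}, which means that it becomes log-elementary in a parameterized regular local model. It may have \emph{norm zero}, as Euler's equation does along its divergent separatrix. The truncated uniformization of \cite{FD,CFD} shows that in their setting there is no other possibility.

Without integrability this fails. Remark \ref{re:example} gives a contact form which has non-zero norm and is not dominant. Its explicit value in the sense of \cite{FD} stays bounded, whatever transformations are performed.

We therefore do not use Newton polygons. Instead, we look for a subfield $L$ and a single variable $z$ such that a multiple of $\omega$ is close to
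$$b\,dz+z\alpha+\eta,\qquad b,\alpha,\eta\ \text{defined over } L .$$
Section \ref{se:discs} shows that a small disc in the variable $z$ then gives a final model, provided that the pair $(\alpha,b)$ is \emph{primitive}, that is, has non-zero reduction along $\nu$. Sections \ref{se:norm} and \ref{se:rect} prove a flow-box theorem for derivations of complete valued fields. It allows us to imitate the proof of Darboux's theorem in Section \ref{se:affine}, and so to find $L$ and $z$.

To obtain a primitive pair for a valuation of any rank, we use the integrable systems attached to an arbitrary $1$-form. The next statement is proved in Section \ref{se:systems}; the notation is explained in Section \ref{se:log}.

\begin{theo}\label{th:III}
Let $F$ be a valued field of finite transcendence degree over $k$. Every integrable subspace $W\subset\Omega_F^{(s)}$ which is not contained in $\Omega_F$ contains a primitive form.
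\end{theo}

Section \ref{se:final} puts these results together.

\section{Preliminaries}

\subsection{Valuations}

All fields contain $k$, all valuations and derivations are trivial on $k$, and $\Omega_F=\Omega_{F/k}$. For a valued field $F$ we write $O_F$ and $\m_F$ for the valuation ring and its maximal ideal. All our valued fields have finitely many independent variables. Besides Hironaka's theorem, we use three classical facts.
\begin{itemize}
\item \emph{Ostrowski's theorem} \cite{EP}. A henselian field of residue characteristic zero has no proper immediate algebraic extension.
\item \emph{Perron's lemma} \cite{Za,KK}. Given finitely many non-negative elements of a finitely generated ordered abelian group, there is a basis of positive elements in which they have non-negative coordinates.
\item \emph{Abhyankar's lemma} \cite[Exp.~XIII]{SGA}. Let $R$ be a strictly henselian regular local ring of residue characteristic zero, and let $x$ be part of a regular system of parameters. A normal domain which is finite over $R$ and \'etale outside $x_1\cdots x_r=0$ embeds in some $R[x^{1/N}]$.
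\end{itemize}

\begin{prop}\label{pr:models}
If $K/k$ is finitely generated and $\Phi\subset O_K\setminus\{0\}$ is finite, there is a parameterized regular local model in which the elements of $\Phi$ are units times monomials in $x$.
\end{prop}
\begin{proof}
Add independent variables to $\Phi$. By Hironaka's theorem, the elements of $\Phi$ are units times monomials in regular parameters $v_j$ at the center of $\nu$ in some model. Apply Perron's lemma to the $\nu(v_j)$ in the group they generate, and lift the resulting basis to Laurent monomials $x_i$. Adjoin the $x_i$ and all Laurent monomials of value zero, and localize at the center. This is a local ring of a smooth toric chart. In it, $x$ is part of a regular system of parameters and each $v_j$ is a unit times a monomial in $x$.
\end{proof}

\subsection{Logarithmic differentials}\label{se:log}

For $s\ge0$ put
$$\Omega_F^{(s)}=\Omega_F\oplus Fe_1\oplus\dots\oplus Fe_s,\qquad de_j=0 .$$
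One may think of the \emph{symbols} $e_j$ as $dT_j/T_j$, for new variables $T_j$ which never occur in the coefficients. A \emph{vector field} is a linear form on $\Omega_F^{(s)}$. It induces a derivation of $F$, and brackets, contractions $\iota$ and Lie derivatives $\Lie$ obey the usual rules. A subspace $W$ is \emph{integrable} if $dW\subset W\wedge\Omega_F^{(s)}$, or equivalently if its annihilator $W^\perp$ is closed under brackets. When one more symbol is needed, we call it $e$.

If $F$ is valued, let $\M_F^{(s)}$ be the $O_F$-submodule generated by the $e_j$ and the forms $df/f$, $f\in F^*$ (compare \cite{GR,Te1}). We omit the indices when they are clear. Note that $d\M\subset\wedge^2\M$.

\begin{lem}\label{le:reduction}
Let $\kappa$ be the residue field of $F$ and let $(x,u)$ be independent variables. There is an isomorphism
$$\M^{(s)}/\m\M^{(s)}\longrightarrow\Omega_\kappa^{(r+s)},$$
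called reduction, which sends $df$ to $d\bar f$ for $f\in O_F$, and sends the $dx_i/x_i$ and the $e_j$ to the $r+s$ symbols. It commutes with $d$.
\end{lem}
\begin{proof}
We may assume that $s=0$ and that $F$ is finitely generated. By Proposition \ref{pr:models}, $\M$ is the directed union of the modules $O_F\Omega_R(\log x')$, over the models $(R;x',u,y)$ in which the $x_i$ are units times Laurent monomials in $x'$. Each module is free on $dx_i/x_i$, $du_l$, $dy_j$. Send these to the $i$-th symbol, to $d\bar u_l$ and to $0$ respectively. Then $df\mapsto d\bar f$ for $f\in R$, so the maps are compatible. The kernel is $\m\M$, since $dy_j=y_j\,(dy_j/y_j)$.

If $\nu(f)=\sum I_i\nu(x_i)$, choose $N$ such that $NI$ is integral and put $g=f^N/x^{NI}$. The reduction of $df/f$ is the closed form $d\bar g/(N\bar g)+\sum I_ie_i$. This gives the last assertion.
\end{proof}

\begin{defi}
A form is \emph{primitive} if it belongs to $\M\setminus\m\M$. It is \emph{dominant} if it is a non-zero multiple of a primitive form.
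\end{defi}

A primitive form remains primitive in any valued extension. Since $e\mapsto e+df/f$ defines an automorphism of $\M$,
\begin{equation}\label{eq:shift}
\alpha+be\ \text{ primitive}\ \Longrightarrow\ \alpha+b\,df/f+be\ \text{ primitive}.
\end{equation}

\begin{rem}\label{re:composite}
Let $\nu'$ be a coarsening of $\nu$, with maximal ideal $\m'$ and module $\M'$. Let $\bar\nu$ be the valuation induced by $\nu$ on the residue field of $\nu'$. We have $\M\subset\M'$, and $\m'\M'\subset c\,\m\M$ whenever $\nu'(c)=0$. By the formula for the reduction of $df/f$, reduction along $\nu'$ maps $\M$ onto the module of $\bar\nu$. Hence a form of $\M'$ is primitive for $\nu$ if and only if its reduction is primitive for $\bar\nu$.
\end{rem}

\section{Discs adapted to a valuation}\label{se:discs}

\subsection{Discs in an immediate extension}

Let $F/L$ be an immediate extension of henselian fields, of any rank, and let $z\in F\setminus L$. A \emph{disc} around $z$ is a pair $(g,c)\in L\times L^*$ with $\nu(z-g)>\nu(c)$. Its \emph{coordinate} is $t=(z-g)/c$. A disc is smaller when $\nu(c)$ is larger. Since the extension is immediate, the values $\nu(z-g)$ have no maximum, and each of them equals $\nu(c)$ for some disc.

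The next two lemmas are a form of Kaplansky's theory of pseudo-convergent sequences \cite{Ka}.

\begin{lem}\label{le:kaplansky}
For every $a$ algebraic over $L$ there is $g\in L$ with $\nu(z-g)>\nu(z-a)$. Every non-zero $P\in L[z]$ belongs to $P(g)(1+tO_L[t])$ for all small discs.
\end{lem}
\begin{proof}
Suppose that $\nu(z-a)\ge\nu(z-g)$ for all $g\in L$. Then $\nu(a-g)\ge\nu(z-g)$. The same holds for the conjugates of $a$, and so for their mean $a_0\in L$. Thus $\nu(z-a_0)$ is maximal, which is impossible.

For small discs we therefore have $\nu(g-a)=\nu(z-a)\le\nu(c)$ for all roots $a$ of $P$. Now use $P=P(g)\prod_a\big(1+ct/(g-a)\big)$.
\end{proof}

Let $w=(w_1,\dots,w_m)$ be elements of $\m_F$, algebraically independent over $L$. We denote by $O_L\{w\}\subset O_F$ the henselization of $O_L[w]$ at $(\m_L,w)$, and we put
$$\N(w)=\bigoplus_i O_L\{w\}\,dw_i\ \oplus\ O_L\{w\}\M_L\ \subset\ \M_F .$$
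This module contains the differentials of all the elements of $O_L\{w\}$.

\begin{lem}\label{le:polydisc}
Let $z_1,\dots,z_m\in F$ be algebraically independent over $L$, and let $L_i$ be the algebraic closure of $L(z_1,\dots,z_i)$ in $F$. Fix finitely many elements of $L_m^*$ and of $\M_{L_m}$. Successively for $i=m,\dots,1$, choose a small enough disc around $z_i$ over $L_{i-1}$, with coordinate $t_i$, and any
$$w_i\in t_i+t_i^2O_{L_{i-1}}[t_i].$$
Then the given functions lie in $L^*\cdot O_L\{w\}^*$ and the given forms lie in $\N(w)$.
\end{lem}
\begin{proof}
The assertion on forms follows from the one on functions. Let $m=1$. We have $O_L\{w_1\}=O_L\{t_1\}$, and these rings grow as the disc shrinks. By Lemma \ref{le:kaplansky} their union is the henselization of $O_{L(z_1)}$, which is $O_{L_1}$ by Ostrowski's theorem. Finally, $L_1^*=L^*O_{L_1}^*$.

In general, write each function as $a\epsilon$, with $a\in L_{m-1}^*$ and $\epsilon\in O_{L_{m-1}}\{w_m\}^*$. The unit $\epsilon$ is defined by an \'etale algebra which involves finitely many elements of $O_{L_{m-1}}$. Apply induction to these elements and to $a$.
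\end{proof}

Any finite subset of $F$ lies in some $L_m$. Comparing components in $\N(t_1,\dots,t_m)$, we get
\begin{gather}
\M_F\cap F\Omega_L=O_F\M_L,\label{eq:pure}\\
dz\in a\M_F+F\Omega_L\ \Longrightarrow\ \nu(z-g)\ge\nu(a)\ \text{ for some } g\in L.\label{eq:radius}
\end{gather}
By faithful flatness, \eqref{eq:pure} gives $\M_F\cap\Omega_L=\M_L$ and $\m_F\M_F\cap\Omega_L=\m_L\M_L$.

We will need coordinates defined over a smaller field. They come from key polynomials in the sense of MacLane \cite{ML}.

\begin{lem}\label{le:key}
Suppose that $L$ is an algebraic closure of a subfield $K_0$. There are arbitrarily small discs for which $K_0[z]$ contains an element $w\in t+t^2O_L[t]$.
\end{lem}
\begin{proof}
Identify a disc with the set $\{a\in L:\nu(z-a)>\nu(c)\}$. The number of roots of a polynomial in it is the order at $t=0$ of its normalized reduction. So a polynomial with $j\ge1$ roots in the disc has a derivative with $j-1$ roots there. In particular, a point of minimal degree over $K_0$ in a disc is the only root of its minimal polynomial in that disc.

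Given a disc $\Delta_0$, take such a point $g_0$, with minimal polynomial $\phi_0$. Put $\Delta=\{a:\nu(z-a)>\nu(z-g_0)\}$ and take $g\in\Delta$ of minimal degree, with minimal polynomial $\phi$. In the sum $\phi_0'(g)/\phi_0(g)=\sum 1/(g-a)$ over the roots of $\phi_0$, the term $a=g_0$ dominates. Hence $c=\phi_0(g)/\phi_0'(g)\in K_0(g)$ has value $\nu(z-g_0)$, and $\Delta$ is the disc $(g,c)$.

Choose $\psi\in K_0[z]$ with $\deg\psi<\deg\phi$ and $\psi(g)=1/(c\phi'(g))$. The only root of $w=\phi\psi$ in $\Delta$ is $g$, and $dw/dt=1$ there. Thus $w=t\prod(1-a_it)$ with $a_i\in O_L$.
\end{proof}

\subsection{A criterion for final models}

Let $K,\nu$ be as in Theorem \ref{th:II}, and extend $\nu$ to an algebraic closure $\bar K$.

\begin{prop}\label{pr:criterion}
Let $K_0\subset K$ be a subfield with algebraic closure $L\subset\bar K$, such that $\bar K/L$ is immediate, and let $z\in K\setminus L$. Let $\omega\in\Omega_K$ be written as $\omega_1+\omega_2$ in $\Omega_{\bar K}$. Suppose that there are $a\in L$ and a primitive form $\alpha+be\in\Omega_L^{(1)}$ such that, for all small discs $(g,c)$ around $z$,
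\begin{enumerate}
\item $\omega\in c\,\m_{\bar K}\M_{\bar K}$;
\item $\omega_1\equiv b\,dz+z\alpha$ modulo $\Omega_L+c\,\m_L\N(t)$;
\item $\omega_2\in a\M_{\bar K}$ and $\nu(a)>\nu(c)$.
\end{enumerate}
Then the conclusion of Theorem \ref{th:II} holds for $\mathcal F=K\omega$.
\end{prop}
\begin{proof}
\emph{Choice of a polydisc.} Add generators of $K$ to $\Phi$, and complete $z_1=z$ to a transcendence basis of $K/K_0$. Lemmas \ref{le:polydisc} and \ref{le:key} give $w_1,\dots,w_m\in K$ such that $A=O_L\{w\}$ satisfies $\Phi\subset L^*A^*$ and $\omega_2\in a\N(w)$. The disc $(g,c)$ around $z$ is chosen last and may be arbitrarily small.

We may assume that $\alpha_c=\alpha+b\,dc/c$ is primitive. This is clear if $b\in\m_L$. If $b$ is a unit, it excludes at most one value $\nu(c)$, because the reduction of $dc/c$ determines $\nu(c)$.

Conditions 2 and 3 give
$$\omega/c\equiv b\,dt+t\alpha_c+\sigma\pmod{\m_L\N(w)},\qquad\sigma\in\Omega_L .$$
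Since $\nu(t)>0$, condition 1 shows that $\sigma\in\m_{\bar K}\M_{\bar K}\cap\Omega_L=\m_L\M_L$. Moreover $t\in w_1+w_1^2A$, $dt\in A\,dw_1+w_1^2A\M_L$ and $c\,w_1'(z)\in1+w_1A$. Hence the form $\omega'=w_1'(z)\,\omega\in\mathcal F$ satisfies
\begin{equation}\label{eq:linear}
\omega'\in w_1\alpha_c+\sum_iA\,dw_i+(\m_L,w_1^2)A\M_L .
\end{equation}

\emph{Descent to a noetherian ring.} For a parameterized regular local model $(R';x,u,y)$ of $K_0$, put $R'_N=R'^{\,sh}[x^{1/N}]\subset O_L$, where $sh$ denotes strict henselization. Any finitely many non-zero elements of $O_L$ are units times monomials in $x^{1/N}$ in a suitable $R'_N$. To see this, add to each element a cofactor such that the product lies in $O_{K_0}\setminus\{0\}$. Write all these elements as fractions, with numerator and unit denominator integral over $O_{K_0}$. Apply Proposition \ref{pr:models} to the products and to the non-zero coefficients and discriminants of the minimal polynomials. Then use Abhyankar's lemma.

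We can therefore choose $R'$ and $N$ as follows. Put $S_0=R'[w]_{(\m_{R'},w)}$ and $B=S_0^{sh}[x^{1/N}]\subset A$. The elements of $\Phi$ are units times monomials in $B$, all the functions occurring in \eqref{eq:linear} lie in $B$, and the forms of $\M_L$ occurring there lie in $R'_N\Omega_{R'}(\log x)$.

Let $S$ be the normalization of $S_0$ in $K$, localized at the center of $\nu$. We have $K\subset\operatorname{Frac}B$. By Kummer theory there is a lattice $\mathbb Z^r\subset\Lambda\subset\frac1N\mathbb Z^r$ such that
$$S^{sh}=S_0^{sh}[\,x^I: I\in\Lambda,\ I\ge0\,].$$
Also $K\cap B=K\cap S^{sh}=S$.

By Perron's lemma, $\Lambda$ has a basis $I_1,\dots,I_r$ with $\nu(x^{I_i})>0$ in which every $I\in\Lambda$ with $I\ge0$ has non-negative coordinates. The divisor $\frac1N\operatorname{div}(x^{NI_i})$ of $S$ becomes principal on $S^{sh}$, so it is principal by faithfully flat descent. Thus there is $\xi_i\in K$ such that $\xi_i/x^{I_i}$ is a unit of $S^{sh}$.

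Let $R$ be the localization of $S[\xi_1,\dots,\xi_r]$ at the center of $\nu$. Its strict henselization is that of the polynomial ring $k(u)[x^{I_1},\dots,x^{I_r},y,w]$ at the origin. So $(R;\xi,u,(y,w))$ is a parameterized regular local model of $K$. The elements of $\Phi$ divide monomials in $x$ in $K\cap B=S$. They are therefore units times monomials in $\xi$.

\emph{The model is final.} The forms $dx_i/x_i,du_l,dy_j,dw_i$ are a basis of $\Omega_R(\log\xi)$, because the $x_i$ are units times monomials in $\xi$ with a non-singular matrix of exponents. The coefficients of $\omega'$ in this basis lie in $K\cap B\subset R$. Those of the $dx_i/x_i$ and $du_l$ generate the ideal in the definition of a log-final point, since that ideal depends only on the class of $\omega'$ modulo the $dy_j$ and $dw_i$.

As $\alpha_c$ is primitive, \eqref{eq:linear} shows that one of these coefficients, say $f$, has $\nu(\partial f/\partial w_1)=0$. The derivation $\partial/\partial w_1$ preserves $R$ and the ideal $(\xi)$, so it maps $(\xi)+\m_R^2$ into $\m_R$. Hence $f\notin(\xi)+\m_R^2$.
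\end{proof}

\section{The K\"ahler norm}\label{se:norm}

Let $F$ carry a valuation of rank one, written as an absolute value. The \emph{K\"ahler seminorm} \cite{Te1} is
$$\|\alpha\|=\inf\{|a|:\alpha\in a\M\}.$$
Let $\hO_F^{(s)}$ be the separated completion of $\Omega_F^{(s)}$. Since $\|df\|\le|f|$, it does not change when $F$ is completed. We call $F$ \emph{admissible} if it is complete and $\hO_F$ has finite dimension. The completion of a field of finite transcendence degree is admissible.

For the rest of this section $F$ is admissible. The linear forms on $\hO_F$ are the bounded derivations, with $\|D\|=\sup|Df|/|f|$. Exterior calculus extends by continuity, and
$$\|\iota_Dd\alpha\|\le\|D\|\,\|\alpha\|,\qquad\|\Lie_D\alpha\|\le\|D\|\,\|\alpha\| .$$
A finite-dimensional normed space over $F$ has bases which are orthogonal up to any factor $1+\epsilon$ \cite{vR}. In particular, a linear form on a subspace extends with its norm multiplied by at most $1+\epsilon$. We call this the \emph{extension property}.

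The next lemma is closely related to the results of \cite[\S4]{Te2}.

\begin{lem}\label{le:distance}
Let $L\subset F$ be a closed subfield with $F/L$ immediate. The map $F\otimes_L\hO_L\to\hO_F$ is isometric, so $L$ is admissible. In its cokernel $\hO_{F/L}$ we have $\|df\|=\dist(f,L)$. For $f\notin L$ this distance is not attained.
\end{lem}
\begin{proof}
The first assertion follows from \eqref{eq:pure}. The inequality $\|df\|\le\dist(f,L)$ is clear, and \eqref{eq:radius} gives the reverse one. The distance is not attained because the extension is immediate.
\end{proof}

\subsection{The field of monomials}

Fix independent variables $(x,u)$. By Hensel's lemma, the algebraic closure $\kappa$ of $k(u)$ in $F$ maps isomorphically onto the residue field. Identify the value group with a subgroup of $\mathbb Q^r$. For each value $I$, Hensel's lemma shows that the elements having a power $f^N\in\kappa\,x^{NI}$ form a one-dimensional $\kappa$-space $C_I$. The closure $C$ of $\bigoplus_IC_I$ is a field, and $F/C$ is immediate.

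Let $V$ be the $\kappa$-span of the orthonormal forms $dx_i/x_i,du_l,e_j$. Reduction identifies it with $\Omega_\kappa^{(r+s)}$, and $\hO_C^{(s)}=C\otimes V$. Every $df/f$ is at distance less than $1$ from an element of $V$.

A form is therefore primitive exactly when it is at distance less than $1$ from a non-zero element of $V$, which is then its reduction. We use this description in $\hO_F^{(s)}$ too. A form is dominant exactly when its class in $\hO_{F/C}=\hO_F^{(s)}/(F\otimes V)$ has strictly smaller norm.

\begin{rem}\label{re:example}
Put $a_i=1-1/i$ for $i\ge2$, $z=\sum x^{a_i}$ and $p=\sum a_ix^{a_i}$. By a theorem of Grigoriev and Singer \cite{GS}, a series whose exponents increase to a finite limit satisfies no algebraic differential equation. So the order in $x$ is a rational archimedean valuation of a rational function field $\mathbb C(x,z,p)$ in three variables. The contact form $\omega=dz-p\,dx/x$ has $\|\omega\|\ge\dist(z,C)\ge|x|$. It is not dominant, since $x\,d/dx$ annihilates it, while this derivation takes a unit value on every primitive form.
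\end{rem}

\subsection{Approximation of subfields}

Suppose that $v=(v_1,\dots,v_p)$ contains independent variables and that the $dv_i$ span $\hO_F$. Then
\begin{equation}\label{eq:dense}
\text{the algebraic closure of $k(v)$ in $F$ is dense in $F$.}
\end{equation}
Indeed, its closure $L$ contains $C$ and $\hO_{F/L}=0$, so Lemma \ref{le:distance} applies.

We also need a perturbation in the sense of \cite[\S3]{Te2}.

\begin{lem}\label{le:move}
Let $E\subset F$ be a dense subfield, $L$ a closed subfield with $F/L$ immediate, and $0<\epsilon<1$. There is an automorphism $\sigma$ of $F$ with $|\sigma f-f|\le\epsilon|f|$ and $\|\sigma\alpha-\alpha\|\le\epsilon\|\alpha\|$ for all $f$ and $\alpha$, with the following property. For some algebraically independent $v_1,\dots,v_p\in E$, the algebraic closure of $k(v)$ in $F$ is a dense subfield of $\sigma L$.
\end{lem}
\begin{proof}
Choose $v^0_1,\dots,v^0_p\in L$, containing independent variables, whose differentials form a basis of $\hO_L$. Complete it to a basis of $\hO_F$ made of exact forms. The dual derivations $\partial_i$ commute. For $v_i\in E$ close to $v_i^0$, the Taylor series
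$$\sigma f=\sum_{J\in\mathbb N^p}\frac{(v-v^0)^J}{J!}\,\partial^Jf$$
defines a ring homomorphism with $|\sigma f-f|\le\epsilon|f|$ and $\sigma v^0=v$. It is bijective because $F$ is complete. The estimate for forms follows from $\|d\log(\sigma f/f)\|\le\epsilon$. Finally, $L$ is algebraically closed in $F$ by Ostrowski's theorem, and \eqref{eq:dense} applies to $L$ and $v^0$.
\end{proof}

\section{Rectification of derivations}\label{se:rect}

In this section $F$ is admissible. Its finite dimension is used through the next lemma.

\begin{lem}\label{le:ode}
Let $L'\subset L\subset F$ be closed subfields with $F/L'$ immediate. Let $D\ne0$ be a bounded derivation with $DL\subset L$, and let $f\notin L$. There are $c_j\in L'$, not all zero, and $\mu>0$ such that $|c_j|\,\|D\|^j=\mu$ whenever $c_j\neq0$, and
$$\dist\Big(\sum_jc_jD^jf,\,L\Big)<\mu\dist(f,L).$$
\end{lem}
\begin{proof}
Take a non-trivial relation $\sum a_j\,d(D^jf)=0$ in $\hO_{F/L}$ and put $\mu=\max|a_j|\,\|D\|^j$. Choose $c_j\in L'$ with $|c_j-a_j|\,\|D\|^j<\mu$, taking $c_j=0$ when possible. Since $\dist(D^jf,L)\le\|D\|^j\dist(f,L)$, Lemma \ref{le:distance} gives the result.
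\end{proof}

\subsection{Strict derivations}

A bounded derivation $D\neq0$ is \emph{strict} if $|Df|<\|D\|\,|f|$ for every $f\ne0$. Equivalently, its restriction to $F\otimes\hO_C$ has norm less than $\|D\|$. For instance, every non-zero bounded $C$-derivation is strict.

\begin{prop}\label{pr:flowbox}
Let $D$ be strict, $\lambda=\|D\|$ and $L=\ker D$. Then $D$ is surjective, $F/L$ is immediate and
\begin{equation}\label{eq:iso}
|Df|=\lambda\dist(f,L)\quad\text{for all } f\in F .
\end{equation}
If $Dz=1$, the ring $L[z]$ is dense in $F$. Consequently $\lambda^{-j}|D^jf|\to0$ for every $f$, and $\hO_F=F\,dz\oplus(F\otimes\hO_L)$.
\end{prop}
\begin{proof}
\emph{First step.} Assume \eqref{eq:iso} and the existence of $z$ with $Dz=1$. We deduce the other assertions. Strictness gives $\dist(f,L)<|f|$ for $f\neq0$, so $F/L$ is immediate. The closure $L_1$ of $L[z]$ is a field, by Lemma \ref{le:kaplansky} and the geometric series. Since $D(L[z])=L[z]$, equality \eqref{eq:iso} gives
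$$\dist(Df,L_1)=\lambda\dist(f,L_1).$$

Suppose that $f\notin L_1$, and apply Lemma \ref{le:ode} to $L\subset L_1$. Let $c_{j_0}$ be the first non-zero coefficient, and replace $f$ by $c_{j_0}D^{j_0}f$. We obtain an operator
$$P=1+\sum_{j\ge1}c'_jD^j,\qquad c'_j\in L,\quad|c'_j|\le\lambda^{-j},$$
with $\dist(Pf,L_1)<\dist(f,L_1)$. But $P$ is an isometry, because $D$ is strict, and it maps $L[z]$ onto itself. This is a contradiction, so $L_1=F$. The image of $D$ is then dense. It is closed by \eqref{eq:iso}, so $D$ is surjective.

\emph{Second step.} Consider the pairs $(D',L')$ where $L'\supset C$ is a closed subfield and $D'$ is a derivation with $D'L'=0$ and $\|D'-D\|<\lambda$. The extension property provides one with $L'=C$. Choose a pair with $\dim\hO_{F/L'}$ minimal.

Suppose that $|D'f|<\lambda\dist(f,L')$ for some $f$. By Lemma \ref{le:distance} there is an $L'$-derivation of norm less than $\lambda$ which takes the value $D'f$ at $f$. Subtracting it from $D'$, we could replace $L'$ by the closure of $L'(f)$, against minimality. Hence $D'$ satisfies \eqref{eq:iso}, with kernel $L'$.

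Take $z\notin L'$ and multiply it by an element of $L'$ so that $|D'z-1|<1$. One more correction of the same kind gives a minimal pair with $D'z=1$. The first step applies to $D'$.

\emph{Third step.} For all $g$ and $\epsilon>0$ we can now solve $D'f=g$ with $|f|\le(1+\epsilon)|g|/\lambda$. Since $\|D-D'\|<\lambda$, successive approximations solve $Df=g$ with the same bound. So $D$ is surjective and satisfies \eqref{eq:iso}, and the first step applies to $D$.
\end{proof}

\subsection{Euler derivations}

The next result is a variant of the theorem of Grigoriev and Singer quoted in Remark \ref{re:example}.

\begin{prop}\label{pr:euler}
Suppose that $F$ has derivations $\theta_1,\dots,\theta_r$ of norm $1$ with $\theta_ix_j=\delta_{ij}x_j$ and $|\theta_iu_l|<1$. Then $F=C$.
\end{prop}
\begin{proof}
By the extension property we may assume that $\theta_iu_l=0$. Then $\theta_i$ acts on $C_I$ as multiplication by the coordinate $I_i$.

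Suppose that $\rho=\dist(f,C)>0$. When $|x|^I>\rho$, the $C_I$-component of $g\in C$ is the same for all $g$ with $|f-g|<|x|^I$. Call it $f_I$.

In Lemma \ref{le:ode} we may normalize $\mu=1$ and replace the coefficients by their residues. This gives non-zero polynomials $Q_i\in\kappa[T]$ and finite sums $g_i\in\bigoplus_IC_I$ with $|Q_i(\theta_i)f-g_i|<\rho$. Thus $Q_i(I_i)f_I$ is the $C_I$-component of $g_i$. Only finitely many $I$ satisfy $Q_1(I_1)=\dots=Q_r(I_r)=0$, so only finitely many $f_I$ are non-zero. Their sum is an element of $C$ at distance at most $\rho$ from $f$. This contradicts Lemma \ref{le:distance}.
\end{proof}

\section{Primitive forms in integrable systems}\label{se:systems}

\begin{lem}\label{le:rankone}
Let $F$ be admissible and let $W\subset\hO_F^{(s)}$ be integrable. If the reductions of all the primitive forms of $W$ lie in $\Omega_\kappa$, then $W\subset\hO_F$.
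\end{lem}
\begin{proof}
The hypothesis does not depend on the independent variables, since $\Omega_\kappa$ is spanned by the reductions of the $df$ with $f\in O_F$. We argue by induction on $\dim\hO_F$ and distinguish two cases.

\emph{a) Some $Y\in W^\perp$ has a restriction to $F\otimes V$ of norm less than $\|Y\|$.} The derivation $D$ induced by $Y$ is strict, and $|e_j(Y)|<\|D\|$. Proposition \ref{pr:flowbox} gives $h_j$ with $Dh_j=e_j(Y)$ and $|h_j|<1$. Replacing $e_j$ by $e_j-dh_j$ changes neither the hypothesis nor the conclusion, so we may assume that $e_j(Y)=0$.

With $L=\ker D$ we then have $W\subset F\otimes\hO_L^{(s)}$. By integrability, $W$ is stable under $\Lie_Y=D\otimes1$. This operator annihilates the reduced echelon basis of $W$ relative to a basis of $\hO_L^{(s)}$. Hence $W=F\otimes W'$ with $W'\subset\hO_L^{(s)}$. The subspace $W'$ is integrable and satisfies the hypothesis, so induction applies.

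\emph{b) Restriction to $F\otimes V$ is isometric on $W^\perp$.} Choosing a minor of maximal absolute value, we find a subset $\mathcal B$ of the basis $\{dx_i/x_i,du_l,e_j\}$ and a basis $(Y_\beta)_{\beta\in\mathcal B}$ of $W^\perp$ dual to it, with $\|Y_\beta\|=1$. The $Y_\beta$ commute, since their brackets lie in $W^\perp$ and are annihilated by $\mathcal B$.

For a basis element $\beta'\notin\mathcal B$, the form $\beta'-\sum\beta'(Y_\beta)\beta$ is a primitive element of $W$. By hypothesis, $\beta'$ must be one of the $du_l$. Moreover, the derivations $\theta_i$ and $\xi_j$ induced by $Y_{dx_i/x_i}$ and $Y_{e_j}$ satisfy $|\theta_iu_l|<1$ and $|\xi_ju_l|<1$. Proposition \ref{pr:euler} gives $F=C$.

Suppose that $\xi_j\neq0$. Since $\xi_jx_i=0$, there is $l$ such that $f=\xi_ju_l$ has $|f|=\|\xi_j\|<1$. Then
$$|\theta_if|=|\xi_j\theta_iu_l|<|f|\quad\text{for all } i .$$
On the other hand, the residues of the $\theta_if/f$ are the coordinates of the non-zero value of $f$. This is a contradiction. So all the $\xi_j$ vanish, and $Y_{e_j}$ simply extracts the coefficient of $e_j$. Therefore $W\subset\hO_F$.
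\end{proof}

\begin{proof}[Proof of Theorem \ref{th:III}]
We use induction on the rank. For the trivial valuation, every non-zero form is primitive. Otherwise, consider the coarsening of rank one, with module $\M'$ and residue field $\kappa$. Let $\bar W$ be the reduction of $W_0=W\cap\M'$.

The module $\M'/W_0$ is torsion free, hence flat, and so is its second exterior power. Therefore $dW_0\subset W_0\wedge\M'$, and $\bar W$ is integrable.

If $\bar W\subset\Omega_\kappa$, Lemma \ref{le:rankone} applies to the span of $W$ over the completion of $F$. It shows that the forms of $W$ have no component in the symbols, contrary to assumption. So $\bar W\not\subset\Omega_\kappa$. By induction $\bar W$ contains a form which is primitive for the induced valuation. Any lift to $W_0$ is primitive, by Remark \ref{re:composite}.
\end{proof}

\section{Getting affine forms}\label{se:affine}

\subsection{The case of non-zero norm}

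\begin{prop}\label{pr:finite}
Let $F$ be admissible and let $\nu_0$ be a valuation of its residue field, possibly trivial. Let $\omega\in\hO_F^{(s)}$ be non-zero and not dominant. There are a closed subfield $F'$ with $F/F'$ immediate, elements $h,z\in F^*$ and $b\in F'$, and forms $\alpha,\eta\in\hO_{F'}^{(s)}$ such that
\begin{equation}\label{eq:affine}
\|h\omega-(b\,dz+z\alpha+\eta)\|<\|h\omega\|=\dist(z,F').
\end{equation}
Moreover, $\alpha+be$ is primitive and its reduction is primitive for $\nu_0$.
\end{prop}
\begin{proof}
Denote by $\omega^\flat$ the class of $\omega$ in $\hO_{F/C}$. By assumption, $\|\omega^\flat\|=\|\omega\|$.

\medskip
\emph{Elimination of the characteristic directions.} Consider the triples formed by a closed subfield $F_1\supset C$, a form $\varpi\in\hO_{F_1/C}$ and $h\in F^*$, such that $\|h\omega^\flat-\varpi\|<\|\varpi\|$. Choose one with $\dim\hO_{F_1/C}$ minimal, and put $\rho=\|\varpi\|=\|h\omega\|$. We claim that
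\begin{equation}\label{eq:contact}
\max\big\{|\varpi(D)|,\ \|\iota_Dd\varpi-c\,\varpi\|\big\}\ge\rho\,\|D\|
\end{equation}
for every bounded $C$-derivation $D$ of $F_1$ and every $c\in F_1$.

Suppose not. Put $\lambda=\|D\|$ and $L=\ker D$. By Proposition \ref{pr:flowbox} there is $z$ with $Dz=1$ and $|z|$ as close to $1/\lambda$ as we wish. Then $\varpi_1=\varpi-\varpi(D)\,dz$ lies in $F_1\otimes\hO_{L/C}$, and
$$\|\varpi_1-\varpi\|<\rho,\qquad\|\Lie_D\varpi_1-c\,\varpi_1\|<\rho\lambda .$$
We have $|c|\le\lambda$, and we may take $c\in C$. If $|c|=\lambda$, then $\|\Lie_D^j\varpi_1-c^j\varpi_1\|<\rho\lambda^j$, so $\|\Lie_D^j\varpi_1\|=\rho\lambda^j$ for all $j$. This is impossible, because $\Lie_D=D\otimes1$ and $\lambda^{-j}|D^jf|\to0$. Hence $\|\Lie_D\varpi_1\|<\rho\lambda$.

Now apply \eqref{eq:iso} to the coordinates of $\varpi_1$ in an almost orthogonal basis of $\hO_{L/C}$. It shows that $\varpi_1$ is at distance less than $\rho$ from $\hO_{L/C}$. This contradicts minimality and proves \eqref{eq:contact}.

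In particular, $d\varpi$ is non-degenerate on $\ker\varpi$. So there is a Reeb derivation $D$, defined by $\varpi(D)=1$ and $\iota_Dd\varpi=0$. By \eqref{eq:contact} its norm is $1/\rho$. Put $F_2=\ker D$ and choose $z$ with $Dz=1$. Then $\dist(z,F_2)=\rho$. Since $\Lie_D\varpi=0$, we have
$$\varpi=dz+\eta^\flat,\qquad\eta\in\hO_{F_2}^{(s)} .$$
A bounded $C$-derivation $D'$ of $F_2$ extends to one of $F_1$ which annihilates $\varpi$. Thus \eqref{eq:contact} gives
\begin{equation}\label{eq:symplectic}
\|\iota_{D'}d\eta^\flat\|\ge\rho\,\|D'\| .
\end{equation}

\medskip
\emph{The remaining coefficients.} Up to an error of norm less than $\rho$, we have $h\omega=dz+\eta+\zeta$ with $\zeta\in F\otimes V$. Given $\rho'>\rho$, take $g\in F_2$ with $|z-g|<\rho'$. Then $\|dg+\eta+\zeta\|<\rho'$, so $(dg+\eta)^\flat$ has norm less than $\rho'$. By Lemma \ref{le:distance} this norm may be computed over $F_2$. Hence $\|dg+\eta+\zeta_0\|<\rho'$ for some $\zeta_0\in F_2\otimes V$, and $\|\zeta-\zeta_0\|<\rho'$. It follows that the coefficients of $\zeta$ have classes in the $\kappa$-vector space
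$$G=\{f:\dist(f,F_2)\le\rho\}\,/\,\{f:\dist(f,F_2)<\rho\}.$$

Complete the class of $z$ to a basis $z,y_1,\dots,y_\ell$ of the subspace spanned by it and these classes. After modifying $\eta$ by an element of $F_2\otimes V$, we get $\|h\omega-\omega'\|<\rho$ for
$$\omega'=dz+z\alpha+\sum_{j=1}^\ell y_j\beta_j+\eta,\qquad\alpha,\beta_j\in V .$$

\medskip
\emph{An integrable system on the residue field.} Let $V_0\subset V$ be the span of the $\beta_j$. We claim that $d\alpha$ and the $d\beta_j$ belong to $V_0\wedge V$. Put
$$\tau=z\,d\alpha+\sum y_j\,d\beta_j,\qquad\gamma=d\eta+\alpha\wedge\eta .$$
Modulo the $\beta_j$ we have $d\omega'+\alpha\wedge\omega'=\tau+\gamma$. Since $\|\omega'\|=\rho$, the extension property gives
\begin{equation}\label{eq:curvature}
|\tau(Y,Y')+\gamma(Y,Y')|\le\rho\,\|Y\|\,\|Y'\|
\end{equation}
for all linear forms $Y,Y'$ on $\hO_{F_2}^{(s)}$ which vanish on $V_0$.

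Let $\xi\in V^*$ vanish on $V_0$, and extend it to $Y_0$ on $\hO_{F_2}^{(s)}$ with $\|Y_0\|\le1+\epsilon$. View the $C$-derivations $D'$ as the linear forms which vanish on $V$. For them $\tau(Y_0,D')=0$, so
$$|\gamma(Y_0,D')|\le\rho(1+\epsilon)\|D'\| .$$
On $C$-derivations, $\gamma$ coincides with $d\eta^\flat$. By \eqref{eq:symplectic} there is a unique extension $Y$ of $\xi$ with $\gamma(Y,D')=0$ for all $D'$, and $\|Y-Y_0\|\le1+\epsilon$. As $Y$ does not depend on $\epsilon$, we have $\|Y\|\le1$.

Apply \eqref{eq:curvature} to the extensions $Y,Y'$ of two such forms $\xi,\xi'$. The element $\tau(\xi,\xi')$ is at distance at most $\rho$ from $-\gamma(Y,Y')\in F_2$. A positive distance to $F_2$ is never attained, so the class of $\tau(\xi,\xi')$ in $G$ is zero. The independence of $z,y_1,\dots,y_\ell$ gives $d\alpha(\xi,\xi')=d\beta_j(\xi,\xi')=0$, as claimed.

\medskip
\emph{Choice of the variable.} The subspace $\kappa(\alpha+e)+V_0$ of $\Omega_\kappa^{(r+s+1)}$ is integrable and is not contained in $\Omega_\kappa$. By Theorem \ref{th:III} it contains a $\nu_0$-primitive form
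$$\alpha^*+be,\qquad\alpha^*=b\alpha+\sum c_j\beta_j .$$
Make an invertible $\kappa$-linear change from $(z,y)$ to $(z^*,y^*)$ such that $z-bz^*$ and the $y_j-c_jz^*$ are combinations of the $y_j^*$. Let $F'$ be the closure of $F_2(y^*)$. Then
$$\omega'=b\,dz^*+z^*(\alpha^*+db)+\eta^*,\qquad\eta^*\in\hO_{F'}^{(s)},$$
and $\alpha^*+db+be$ is $\nu_0$-primitive by \eqref{eq:shift}.

Every non-zero $\kappa$-linear combination of $dz^*,dy_1^*,\dots,dy_\ell^*$ has norm $\rho$ in $\hO_{F/F_2}$. These forms are therefore orthogonal over $F$. Since $\hO_{F/F'}$ is the quotient of $\hO_{F/F_2}$ by the $dy_j^*$, we get $\dist(z^*,F')=\rho$.
\end{proof}

\subsection{The case of norm zero}

\begin{prop}\label{pr:null}
Let $E$ have finite transcendence degree over $k$, and let $\bar\nu$ be a non-trivial valuation of $E$. Let $F$ be the completion of $E$ for the coarsening of rank one. Suppose that $0\ne\omega\in\Omega_E$ and $\|\omega\|=0$. There are $h\in E^*$ and a transcendence basis $(v,z)$ of $E$ such that the algebraic closure of $k(v)$ in $F$ is dense and, with $\partial=\partial/\partial z$, the form
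$$\Lie_\partial(h\omega)+h\omega(\partial)\,e$$
is primitive for $\bar\nu$.
\end{prop}
\begin{proof}
Adding a form of norm less than $1$ does not affect $\bar\nu$-primitivity. The $2$-form $\sigma=d\omega-e\wedge\omega$ satisfies $d\sigma=e\wedge\sigma$, so its kernel is closed under brackets. The annihilator of this kernel is a version of Cartan's characteristic system \cite{EDS}. It consists of the forms
$$\iota_Y\sigma=\iota_Yd\omega+\omega(Y)\,e-e(Y)\,\omega,$$
and it is not contained in $\Omega_E$. The last term has norm zero. Thus Theorem \ref{th:III} gives a derivation $D$ of $E$ such that
$$\Psi(D)=\iota_Dd\omega+\omega(D)\,e$$
is $\bar\nu$-primitive.

Extend $\Psi$ to an $F$-linear map $\operatorname{Der}_k(E,F)\to\hO_F^{(1)}$. It vanishes on bounded derivations, since $\|\omega\|=0$. Choose a transcendence basis $(v^0,z_1,\dots,z_m)$ of $E$ such that $v^0$ contains independent variables of $F$ and $dv^0$ is a basis of $\hO_F$. After subtracting a bounded derivation and reordering, we have
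$$D=\sum c_j\,\partial/\partial z_j,\qquad c_j\in F,\quad c_1\ne0 .$$

Each element of $F$ is a limit of elements $a\in E$ whose derivatives $\partial a/\partial z_i$ tend to zero. By \eqref{eq:dense}, it suffices to see this for a root of an irreducible polynomial $\phi$ over $k(v^0)$. Start from an element of $E$ close to the root and iterate $a\mapsto a-\phi(a)/\phi'(a)$. The iterates converge to the root. Their derivatives tend to zero, because the derivative of this map vanishes at the root.

Approximate $c_j/c_1$ in this way by $a_j\in E$, and $c_1$ by $h\in E$. Put $z=z_1$, and let $v$ consist of $v^0$ and the $z_j-a_jz_1$ for $j\ge2$. For good enough approximations, $(v,z)$ is a transcendence basis and $h\partial$ is close to $D$. So $\Psi(h\partial)$ is $\bar\nu$-primitive. Up to a form of norm zero, the form in the statement equals $\Psi(h\partial)+h\,d(\omega(\partial))$. It is primitive by \eqref{eq:shift}.
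\end{proof}

\section{Proof of the main Theorem}\label{se:final}

We first prove Theorem \ref{th:II}. Let $0\ne\omega\in\mathcal F$. If $\omega$ is dominant, we may assume that it is primitive, and write $\omega=\sum a_i\,df_i/f_i$ with $a_i,f_i\in O_K\setminus\{0\}$. Apply Proposition \ref{pr:models} to $\Phi$, the $a_i$ and the $f_i$. Then $\omega\in\Omega_R(\log x)$, and it is log-elementary because its reduction is not zero.

Suppose from now on that $\omega$ is not dominant. Let $\nu'$ be the finest coarsening of $\nu$ for which it is dominant; this may be the trivial valuation. Normalize $\omega$ to be primitive for $\nu'$. Let $E$ be the residue field of $\nu'$, with the induced valuation $\bar\nu$. Choose $x'_1,\dots,x'_s\in K$ whose $\nu'$-values form a rational basis, and let $\bar\omega\in\Omega_E^{(s)}$ be the reduction of $\omega$.

Write $|\cdot|$ for the coarsening of rank one of $\bar\nu$, and $F$ for the completion of $E$. By Remark \ref{re:composite}, $\bar\omega$ is not dominant for $|\cdot|$. Extend $\nu$ to $\bar K$. The residue field $\bar E$ of $\nu'$ on $\bar K$ is an algebraic closure of $E$, and $\bar\nu$ and $|\cdot|$ extend to it.

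\paragraph{Choice of variables in $E$.}
Suppose first that $\|\bar\omega\|>0$. Apply Proposition \ref{pr:finite}, taking for $\nu_0$ the valuation induced by $\bar\nu$. Its conclusions are stable under small perturbations. By Lemma \ref{le:move}, we may assume that $F'$ is the closure of the algebraic closure $F_0$ of $k(v)$ in $F$, where the $v_i\in E$ are algebraically independent. We may then take $h$ and $z$ in $E$, and $b,\alpha,\eta$ defined over $F_0$. Embed the algebraic extension $EF_0$ of $E$ in $\bar E$, compatibly with $\bar\nu$. By Lemma \ref{le:kaplansky}, the distance from $z$ to $\overline{k(v)}$ is $\dist(z,F')$.

If $\|\bar\omega\|=0$, then $\bar\omega\in\Omega_E$, and we take $h,v,z$ from Proposition \ref{pr:null}.

In both cases we multiply $\omega$ by a lift of $h$, so that $h=1$. The elements $v,z$ are algebraically independent, the extension $\bar E/\overline{k(v)}$ is immediate for $|\cdot|$, and
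$$\rho:=\dist\big(z,\overline{k(v)}\big)=\|\bar\omega\| .$$

\paragraph{Lifting to $K$.}
Complete $(v,z)$ to a transcendence basis of $E$ and lift it to $K$. The algebraic closure of the field generated by the lifts maps isomorphically onto $\bar E$. We use this to view $\bar E$ inside $\bar K$. Then $v_i,z\in K$, and $\nu$ restricts to $\bar\nu$. Identify $e_j$ with $dx'_j/x'_j$. Now $\bar\omega$ is a form over $\bar K$, and $\omega-\bar\omega\in\m'\M'$, where $\m'$ and $\M'$ refer to $\nu'$ on $\bar K$.

Put $K_0=k(x',v)$ and let $L$ be its algebraic closure. For $\nu'$, the field $L$ has the same value group as $\bar K$, and its residue field is $\overline{k(v)}$. Hence $\bar K/L$ is immediate for $\nu$.

For small discs $(g,c)$ around $z$ over $L$, the element $c$ is a $\nu'$-unit. Write $|c|$ for the absolute value of its residue. Then $|c|>\rho$, and $|c|$ tends to $\rho$ as the disc shrinks.

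By Remark \ref{re:composite}, the module $c\,\m_{\bar K}\M_{\bar K}$ contains $\m'\M'$. It also contains every form over a subfield of $\bar E$ whose norm is less than $|c|$. So condition 1 of Proposition \ref{pr:criterion} holds. It remains to check conditions 2 and 3.

\paragraph{The case $\rho>0$.}
Put $\omega_1=b\,dz+z\alpha+\eta$. The form $\alpha+be$ is defined over $L$ and is primitive for $\nu$, by Remark \ref{re:composite}. Condition 2 is clear. Condition 3 holds for any $a\in\overline{k(v)}$ with $\|\bar\omega-\omega_1\|<|a|<\rho$, and such an element exists by \eqref{eq:affine}.

\paragraph{The case $\rho=0$.}
Put $\omega_1=\bar\omega$. Condition 3 holds with some $a\in L\cap\m'$. Write $\bar\omega=B\,dz+H$, where $H$ is a combination of the $dv_i$, and denote $\partial/\partial z$ by a dot.

By Lemma \ref{le:polydisc}, $B$ and the coefficients of $H$ lie in $a_0O_L\{t_0\}$, where $t_0$ is the coordinate of a fixed small disc and $a_0\in L$ is a $\nu'$-unit. Expand them to first order at the center $g$ of a smaller disc $(g,c)$, and put $\alpha_g=\dot B(g)\,dg+\dot H(g)$. Using $dz=dg+d(ct)$, we obtain
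\begin{gather*}
\bar\omega\equiv B(g)\,d(ct)+ct\,\alpha_g\pmod{\Omega_L+a_1c^2\N(t)},\\
\alpha_g+B(g)\,e\equiv\Lie_\partial\bar\omega+B\,e\pmod{a_1c\,\M_{\bar K}^{(1)}},
\end{gather*}
where $a_1\in L$ is a $\nu'$-unit which does not depend on the disc.

Since $|c|\to0$, we have $a_1c\in\m_L$ for small discs. By Proposition \ref{pr:null} and \eqref{eq:pure}, the forms $\alpha_g+B(g)e$ are then primitive over $L$, and they are congruent to each other modulo $\m_L\M_L^{(1)}$. Take one of them as $\alpha+be$. The first congruence is now condition 2.

In both cases Proposition \ref{pr:criterion} applies. This proves Theorem \ref{th:II}.

\paragraph{End of the proof of Theorem \ref{th:I}.}
Take for $\Phi$ non-zero generators of the ring of an affine chart of $X_0$ containing the center of $\nu$. The ring $R$ given by Theorem \ref{th:II} dominates the local ring of that center. Let $X_1$ be a projective model having $R$ as a local ring. The closure of the graph of $X_1\dashrightarrow X_0$ dominates $X_0$, and $R$ is still its local ring at the center of $\nu$. Resolve its singularities without modifying the regular locus \cite{Hi}. The resulting model $X$ has the required properties. \qed

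\begin{thebibliography}{99}

\bibitem{BS} \textsc{Belotto da Silva, A. \& Spicer, C.},
\textit{On log canonical locally free foliations: local characterisation and relative resolution.} arXiv:2612.13506, 2026.

\bibitem{EDS} \textsc{Bryant, R. \& Chern, S. S. \& Gardner, R. \& Goldschmidt, H. \& Griffiths, P.},
\textit{Exterior differential systems.} Springer, 1991.

\bibitem{Ca} \textsc{Cano, F.},
\textit{Reduction of the singularities of codimension one singular foliations in dimension three.} Annals of Mathematics, 2004, vol. 160, p. 907--1011.

\bibitem{CFD} \textsc{Cano, F. \& Fern\'andez-Duque, M.},
\textit{Truncated local uniformization of formal integrable differential forms.} arXiv:1808.09067, 2018.

\bibitem{CRS} \textsc{Cano, F. \& Roche, C. \& Spivakovsky, M.},
\textit{Reduction of singularities of three-dimensional line foliations.} RACSAM, 2014, vol. 108, p. 221--258.

\bibitem{EP} \textsc{Engler, A. J. \& Prestel, A.},
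\textit{Valued fields.} Springer, 2005.

\bibitem{FD} \textsc{Fern\'andez-Duque, M.},
\textit{Local uniformization of foliations for rational archimedean valuations.} arXiv:1611.08730, 2016.

\bibitem{GR} \textsc{Gabber, O. \& Ramero, L.},
\textit{Almost ring theory.} Lecture Notes in Mathematics, vol. 1800, Springer, 2003.

\bibitem{GS} \textsc{Grigoriev, D. Yu. \& Singer, M. F.},
\textit{Solving ordinary differential equations in terms of series with real exponents.} Transactions of the AMS, 1991, vol. 327, p. 329--351.

\bibitem{SGA} \textsc{Grothendieck, A.},
\textit{Rev\^etements \'etales et groupe fondamental (SGA 1).} Lecture Notes in Mathematics, vol. 224, Springer, 1971.

\bibitem{Hi} \textsc{Hironaka, H.},
\textit{Resolution of singularities of an algebraic variety over a field of characteristic zero: I, II.} Annals of Mathematics, 1964, vol. 79, p. 109--326.

\bibitem{Ka} \textsc{Kaplansky, I.},
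\textit{Maximal fields with valuations.} Duke Mathematical Journal, 1942, vol. 9, p. 303--321.

\bibitem{KK} \textsc{Knaf, H. \& Kuhlmann, F.-V.},
\textit{Abhyankar places admit local uniformization in any characteristic.} Annales scientifiques de l'ENS, 2005, vol. 38, p. 833--846.

\bibitem{ML} \textsc{MacLane, S.},
\textit{A construction for absolute values in polynomial rings.} Transactions of the AMS, 1936, vol. 40, p. 363--395.

\bibitem{NS} \textsc{Novacoski, J. \& Spivakovsky, M.},
\textit{Reduction of local uniformization to the rank one case.} Valuation theory in interaction, European Mathematical Society, 2014, p. 404--431.

\bibitem{vR} \textsc{van Rooij, A. C. M.},
\textit{Non-archimedean functional analysis.} Marcel Dekker, 1978.

\bibitem{Se} \textsc{Seidenberg, A.},
\textit{Reduction of singularities of the differential equation $Ady=Bdx$.} American Journal of Mathematics, 1968, vol. 90, p. 248--269.

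\bibitem{Te1} \textsc{Temkin, M.},
\textit{Metrization of differential pluriforms on Berkovich analytic spaces.} arXiv:1410.3079, 2014.

\bibitem{Te2} \textsc{Temkin, M.},
\textit{Topological transcendence degree.} arXiv:1610.09162, 2016.

\bibitem{Za} \textsc{Zariski, O.},
\textit{Local uniformization on algebraic varieties.} Annals of Mathematics, 1940, vol. 41, p. 852--896.

\end{thebibliography}
\end{document}
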